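\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{conv}{Notation and conventions}
\numberwithin{equation}{section}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cone}{Cone}
\newcommand{\D}{\mathbf D}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
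\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}

\title[SOD, holomorphic forms and canonical base loci]{Semiorthogonal decompositions, holomorphic forms, and the dimension of the canonical base locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kawatani and Okawa proved that one component of any semiorthogonal decomposition of the derived category of a smooth projective $n$-fold is supported in the canonical base locus. We replace the base locus by a smaller subscheme, defined by holomorphic forms of all degrees. If this subscheme has dimension less than $n/2$, we show that the component is a universal phantom. Both the bound and the conclusion are optimal. Exceptional objects occur once the dimension reaches $n/2$, and for large $n$ every universal phantom occurs on a minimal $n$-fold whose canonical base locus has dimension at most $(\log n)^2$.
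\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$, and let $\D(X)$ be its bounded derived category of coherent sheaves. A basic restriction on a semiorthogonal decomposition (SOD) $\D(X)=\langle\cA,\cB\rangle$ was found by Kawatani and Okawa \cite[Theorem 1.2]{KO}: one of $\cA,\cB$ is supported in the canonical base locus $\Bs|\omega_X|$. They deduced that every SOD is trivial when this locus is finite.

The theorem has since been improved in two ways. The first is to shrink the locus. Lin \cite{Lin} replaced it by the common base locus of the line bundles $\omega_X\otimes\alpha$ with $\alpha\in\Pic^0X$. Caucci \cite{Cau} identified the latter with the base locus relative to the Albanese map, and Okawa \cite{Oka} proved a general relative version. The second is to ask which subsets can support a component. Pirozhkov \cite{Pi2} proved that every SOD is trivial if $\omega_X$ is nef and $\dim\Bs|\omega_X|\le1$, and in \cite{Pi3} he constrained the maps from a support to abelian varieties. See also \cite{CN} for threefolds near the Noether line.

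This paper advances in both directions. To shrink the locus we use holomorphic forms of every degree. Let $\cJ_X\subset\cO_X$ be the smallest coherent ideal $\cJ$ such that
\begin{equation}\label{eq:closed}
\sigma\wedge df_1\wedge\dots\wedge df_q\in\cJ\cdot(\omega_X\otimes\alpha)
\end{equation}
for all $0\le q\le n$, all $\alpha\in\Pic^0X$, all $\sigma\in H^0(X,\Omega_X^{n-q}\otimes\alpha)$ and all local sections $f_1,\dots,f_q$ of $\cJ$. It is computed by starting from the zero ideal and repeatedly adjoining the coefficients of the forms \eqref{eq:closed}. The first step gives the ideal of Lin's locus, and the later steps differentiate it. In particular $V(\cJ_X)\subset\Bs|\omega_X|$.

\begin{theorem}[$=$ part of Theorem \ref{th:forms}]\label{th:A}
For any SOD $\D(X)=\langle\cA,\cB\rangle$, the ideal $\cJ_X$ annihilates all objects of $\cA$ or all objects of $\cB$. In particular that component is supported in $V(\cJ_X)$, and the SOD is trivial if $\cJ_X=\cO_X$.
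\end{theorem}

This settles the case of Oguiso's example, which was left open in \cite[Section 5]{KO}.

\begin{corollary}[$=$ Example \ref{ex:oguiso}]
The derived category of Oguiso's minimal $n$-fold of Kodaira dimension one has no non-trivial SOD.
\end{corollary}

We next turn to the dimension of the locus. By the Ionescu--Wi\'sniewski inequality \cite{Wis}, the curves in a $K_X$-negative extremal ray sweep out a set of dimension at least $n/2$. So $X$ is minimal as soon as $\dim\Bs|\omega_X|<n/2$. The same bound governs SODs. Recall from \cite{GO} that an admissible subcategory $\cP$ is a \emph{universal phantom} if $K_0(\cP\boxtimes\D(T))=0$ for all smooth projective $T$. We allow $\cP=0$. A universal phantom has trivial Grothendieck group and Hochschild homology, and non-zero ones exist by \cite{GO}.

\begin{theorem}[$=$ Corollary \ref{cr:half}]\label{th:B}
Suppose that $\dim V(\cJ_X)<n/2$, for instance that $\dim\Bs|\omega_X|<n/2$. Then in every SOD $\D(X)=\langle\cA,\cB\rangle$ one of the two components is a universal phantom.
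\end{theorem}

The bound is sharp for every $n\ge2$ (Example \ref{ex:sharp}). In view of \cite{KO,Pi2} one would hope to conclude that the SOD is trivial. Our last theorem shows that this is false, even far below the bound.

\begin{theorem}[$=$ Theorem \ref{th:existence}]\label{th:C}
Let $\cP$ be a universal phantom. For every sufficiently large $n$ there is a smooth projective $n$-fold $X$ such that $\omega_X$ is semiample,
\[
\dim\Bs|\omega_X|\le(\log n)^2,
\]
and $\cP$ is equivalent to an admissible subcategory of $\D(X)$ supported in $\Bs|\omega_X|$.
\end{theorem}

Hence the conclusion of Theorem \ref{th:B} is exact.

\begin{corollary}
The categories which occur as admissible subcategories supported in the canonical base locus of some smooth projective variety $X$ with $\dim\Bs|\omega_X|<\frac12\dim X$ are precisely the universal phantoms.
\end{corollary}

In particular, a nef and effective canonical bundle does not force indecomposability, as predicted in \cite[Conjecture A]{CN}, even when the base locus is very small. We do not determine the least dimension of a base locus which carries a phantom. The case $\dim\Bs|\omega_X|=2$, $n\ge5$ remains open, and our examples are not of general type.

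The proof of Theorem \ref{th:A} extends to all degrees the Hochschild-homological proof of the Kawatani--Okawa theorem in \cite[Section 5]{Pi1}, and combines it with a differentiation argument. The resulting procedure resembles Kohn's algorithm for multipliers \cite{Koh}, without the step of taking radicals. The main step towards Theorem \ref{th:C} is Theorem \ref{th:free}: a cyclic group of any order can act freely on a variety of bounded dimension while acting trivially on a given universal phantom inside it. Its proof builds on Orlov's geometric gluing \cite{Or2}, and on Efimov's idea \cite{Efi} that a phantom has no finiteness obstruction in the sense of Wall.

\begin{conv}
We work over $\bC$. Varieties are connected unless stated otherwise, and all functors are derived. The support $\Supp\cC$ of an admissible subcategory is the union of the supports of its objects. It is closed, since $\cC$ has a classical generator. For $E\in\D(X)$ we put
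\[
\Ann(E)=\ker\bigl(\cO_X\to\mathcal Ext^0(E,E)\bigr).
\]
This is a coherent ideal with zero set $\Supp E$. An ideal \emph{annihilates} $E$ if it lies in $\Ann(E)$. We write $\bP(V)=\operatorname{Proj}\operatorname{Sym}V$.
\end{conv}

\section{Preliminaries}

\subsection{Projection kernels}

We denote a Fourier--Mukai kernel and its functor by the same letter, convolution by juxtaposition, and the structure sheaf of the diagonal by $I$. Every kernel $K$ has a right adjoint $K^R$, with unit and counit given by morphisms of kernels \cite{CW}. The same holds for kernels which are equivariant under the diagonal action of a finite group. A morphism of kernels is an isomorphism if it induces an isomorphism of functors, as one sees by evaluating its cone on skyscraper sheaves.

Let $\cC\subset\D(X)$ be admissible. By \cite[Theorem 7.1]{Kuz} and its proof there are morphisms of kernels
\[
\eta\colon I\to\Pi,\qquad\varepsilon\colon\Pi'\to I
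\]
which induce the unit of the left projection and the counit of the right projection onto $\cC$. Thus $\Pi$ kills ${}^\perp\cC$, $\Pi'$ kills $\cC^\perp$, and $\Pi\Pi\simeq\Pi$. If $Z=\Supp\cC$, then $\Pi(\cO_x)$ is supported in $Z$ for all $x$ and vanishes for $x\notin Z$. Hence
\begin{equation}\label{eq:supp}
\Supp\Pi\subset Z\times Z.
\end{equation}
The class $[\Pi]$ acts on $K_0(X\times T)$ as a projector onto $K_0(\cC\boxtimes\D(T))$, and $\Pi$ itself lies in $\D(X)\boxtimes\cC$. Therefore $\cC$ is a universal phantom if and only if $[\Pi]=0$ in $K_0(X\times X)$.

\subsection{Cyclic covers}

The next lemma produces varieties with small canonical base locus.

\begin{lemma}\label{lm:cover}
Let $M$ be a line bundle on a smooth projective variety $Z$. Let $a,c\ge1$ and $r\ge2$, and put $b=(r-1)a-1$. Assume that $b\ge c$, and that $M^r$ and $\omega_Z\otimes M^b$ are globally generated. Then there is a closed embedding $i\colon Z\to X$ of codimension $c$ into a smooth projective variety with the following properties.
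\begin{enumerate}
\item $\dim\Bs|\omega_X|\le\dim Z$.
\item If $\omega_Z\otimes M^c$ is semiample, so is $\omega_X$.
\item The functor $i_*$ is fully faithful on any full triangulated subcategory $\cC\subset\D(Z)$ such that $\Hom^*(E\otimes M^j,E')=0$ for all $E,E'\in\cC$ and $1\le j\le c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P=\bP(\cO_Z\oplus M^{\oplus c})$ and $\xi=\cO_P(1)$. The summands give a section $w$ of $\xi$ and sections $t_1,\dots,t_c$ of $\xi\otimes M^{-1}$. The common zero locus of the $t_j$ is a copy of $Z$ with conormal bundle $M^{\oplus c}$, on which $\xi$ is trivial.

The bundle $\xi^r$ is generated by $w^r$ and the $t_j^r\,H^0(M^r)$. So a general section of $(\xi^a)^r$ has a smooth non-empty zero locus and is a non-zero constant on $Z$. Let $\pi\colon X\to P$ be the associated cyclic cover of degree $r$. Then $X$ is smooth and connected, and $\pi^{-1}(Z)$ consists of $r$ disjoint copies of $Z$ with conormal bundle $M^{\oplus c}$. Let $i$ be the inclusion of one of them.

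From $\omega_P=\xi^{-c-1}\otimes\omega_Z\otimes M^c$ we get
\[
\omega_X=\pi^*\bigl(\xi^{b-c}\otimes\omega_Z\otimes M^c\bigr)=\pi^*\bigl((\xi\otimes M^{-1})^{b-c}\otimes\omega_Z\otimes M^b\bigr).
\]
The first expression gives (2), and the second gives $\Bs|\omega_X|\subset\pi^{-1}(Z)$. The kernel of $i^*i_*$ has cohomology sheaf $\Delta_*\bigwedge^j(M^{\oplus c})$ in degree $-j$. Hence the cone of $i^*i_*E\to E$ is an iterated extension of shifts of the objects $E\otimes M^j$ with $1\le j\le c$. This gives (3).
\end{proof}

\subsection{Free actions}

We need the Godeaux--Serre construction \cite{Ser} with a prescribed subscheme, as in the Bertini theorems of \cite{AK}.

\begin{lemma}\label{lm:serre}
Let a finite group $G$ act freely on a projective scheme $W$ whose tangent spaces have dimension at most $e$. Then $W$ has an equivariant closed embedding into a smooth projective variety of dimension $2e+2$ on which $G$ acts freely.
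\end{lemma}

\begin{proof}
Put $m=2e+2$ and embed $W$ equivariantly in $\bP^N=\bP(V)$. After adding copies of the regular representation to $V$, we have $N>m$, and the non-free locus $\Sigma\subset\bP^N$ has codimension greater than $m$. The quotient map is \'etale along $W$. So the invariant forms of a suitable degree which vanish on $W$ generate its ideal sheaf.

Let $Y$ be cut out by $N-m$ general such forms. By Bertini's theorem $Y$ misses $\Sigma$ and is smooth of dimension $m$ outside $W$. At a point of $W$, the differentials of all these forms span a space of dimension at least $N-e$. Linear dependence of $N-m$ of them is therefore a condition of codimension at least $m-e+1>\dim W$. Hence $Y$ is also smooth of dimension $m$ along $W$. It is connected because it is a complete intersection.
\end{proof}

\section{Constraints in arbitrary dimensions}

\subsection{Constraints from holomorphic forms}

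\begin{theorem}\label{th:forms}
Let $X$ be a smooth projective variety.
\begin{enumerate}
\item If $\cC\subset\D(X)$ is admissible and $\Supp\cC\ne X$, then $\cJ_X$ annihilates every object of $\cC$.
\item For any SOD $\D(X)=\langle\cA,\cB\rangle$, the ideal $\cJ_X$ annihilates every object of $\cA$ or every object of $\cB$.
\end{enumerate}
\end{theorem}

The proof uses one global and one local lemma.

\begin{lemma}\label{lm:compress}
Let $\cC\subset\D(X)$ be admissible, let $\alpha\in\Pic^0X$, and put $K=\Delta_*(\omega_X\otimes\alpha)[q]$. For any $\tau\colon I\to K$ there is $\tau'\colon I\to K$ which factors through $\eta\colon I\to\Pi$ and satisfies $\tau'_E=\tau_E$ for all $E\in\cC$.
\end{lemma}

\begin{proof}
The morphism $\varepsilon\Pi\colon\Pi'\Pi\to\Pi$ is an isomorphism. Serre duality gives ${}^\perp\cC\otimes\omega_X=\cC^\perp$, and admissible subcategories are invariant under $\Pic^0X$ by \cite[Section 3.3]{KO}. So $\Pi'K$ kills ${}^\perp\cC$, and $\Pi'K\eta$ is an isomorphism. Define $\tau'$ as the composite
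\[
I\xrightarrow{\eta}\Pi\xrightarrow{(\varepsilon\Pi)^{-1}}\Pi'\Pi\xrightarrow{\Pi'\tau\Pi}\Pi'K\Pi\xrightarrow{(\Pi'K\eta)^{-1}}\Pi'K\xrightarrow{\varepsilon K}K.
\]
For $E\in\cC$ both $\eta_E$ and $\varepsilon_E$ are invertible. Naturality then gives $\tau'_E=\varepsilon_{KE}\circ\Pi'(\tau_E)\circ\varepsilon_E^{-1}=\tau_E$.
\end{proof}

Let $V\subset X$ be an affine open subset with \'etale coordinates $z_1,\dots,z_n$, on which $E\in\D(X)$ is represented by a bounded complex $(C,\delta)$ of finite free modules with chosen bases. Write $\partial_i=\partial/\partial z_i$. Differentiating $\delta^2=0$ once and twice shows that the matrices $\partial_i\delta$ are cocycles in $\End(C)$ whose classes anticommute. We obtain a homomorphism of graded $\cO(V)$-algebras
\[
\chi\colon\Gamma\bigl(V,{\textstyle\bigwedge^\bullet}T_X\bigr)\to H^\bullet(\End(C)),\qquad\partial_i\mapsto[\partial_i\delta].
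\]
Its kernel in degree zero is $\Gamma(V,\Ann(E))$.

\begin{lemma}\label{lm:derivation}
For $f\in\Gamma(V,\Ann(E))$, the kernel of $\chi$ is stable under contraction with $df$.
\end{lemma}

\begin{proof}
Write $f\cdot\mathrm{id}=[\delta,h]$, with $h$ of degree $-1$ and graded commutators. Since $f$ is central, the odd $\cO(V)$-linear derivation $[h,-]$ anticommutes with $[\delta,-]$. So it induces a derivation $D$ of $H^\bullet(\End(C))$. Differentiation gives
\[
(\partial_if)\cdot\mathrm{id}=[h,\partial_i\delta]+[\delta,\partial_ih],
\]
that is, $D\chi(\partial_i)=\chi(\partial_if)$. By the Leibniz rule $D\chi(v)=\chi(df\mathbin{\lrcorner}v)$ for every polyvector field $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:forms}]
(1) Fix $E\in\cC$. It suffices to show that $\Ann(E)$ satisfies \eqref{eq:closed}. Regard $\sigma\in H^0(\Omega^{n-q}_X\otimes\alpha)$ as a section $v$ of $\bigwedge^qT_X\otimes\omega_X\otimes\alpha$. Contract $v$ with the $q$-th exterior power of the universal Atiyah class $I\to\Delta_*\Omega_X^1[1]$. This gives a morphism $\tau\colon I\to K=\Delta_*(\omega_X\otimes\alpha)[q]$.

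Take $V$ and $(C,\delta)$ as above, with $\omega_X\otimes\alpha$ trivialized on $V$. The Atiyah class of $E|_V$ is represented up to sign by $\sum_i\partial_i\delta\otimes dz_i$. So $\tau_E|_V$ is a non-zero constant multiple of $\chi(v)$.

Let $\tau'$ be given by Lemma \ref{lm:compress}. Since $V$ is affine,
\[
\Hom_{V\times V}(I,K)=\Gamma\bigl(V,{\textstyle\bigwedge^q}T_X\otimes\omega_X\otimes\alpha\bigr),
\]
compatibly with shrinking $V$. By \eqref{eq:supp}, the section corresponding to $\tau'$ vanishes outside $\Supp\cC$. It is therefore zero. Both $I$ and $K$ are supported on the diagonal, so this implies $\tau'_E|_V=0$. As $\tau'_E=\tau_E$, we get $\chi(v)=0$.

Now let $f_1,\dots,f_q\in\Gamma(V,\Ann(E))$. By Lemma \ref{lm:derivation}, the contraction of $v$ with $df_1,\dots,df_q$ lies in $\Gamma(V,\Ann(E))$. Up to sign it is the coefficient of $\sigma\wedge df_1\wedge\dots\wedge df_q$.

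(2) We may assume $\cJ_X\ne0$. Then some $\omega_X\otimes\alpha$ has a section $s\ne0$. Lemma \ref{lm:compress} with $q=0$ and $\cC=\cA$ gives a section $s'$ such that $s-s'$ acts as zero on $\cA$, while $s'$ acts as zero on ${}^\perp\cA=\cB$. One of these two sections is non-zero. So one of $\cA,\cB$ has support different from $X$, and (1) applies.
\end{proof}

\begin{corollary}\label{cr:smooth}
Suppose that the base scheme $Z$ of $|\omega_X|$ is smooth, and that $\omega_Z$ is generated at each point by the restriction of a holomorphic form on $X$. Then $\D(X)$ has no non-trivial SOD.
\end{corollary}

\begin{proof}
Apply \eqref{eq:closed} to such a form and to local coordinates $f_1,\dots,f_q$ cutting out $Z$. This shows $\cJ_X=\cO_X$.
\end{proof}

For a prime $p\ge5$ let $Q_p\subset\bP^{p-1}$ be the Fermat hypersurface of degree $p$. It has a nowhere vanishing top form $\psi$, and $H^i(\cO_{Q_p})=0$ for $0<i<p-2$. The group $\mu_p$ acts on $Q_p$ by $x_j\mapsto\zeta^jx_j$. This action, which we call \emph{standard}, is free and preserves $\psi$.

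\begin{example}\label{ex:oguiso}
Let $\mu_p$ act on a smooth projective curve $C$ with a non-zero invariant $1$-form $\gamma$, and put $X=(Q_p\times C)/\mu_p$. Oguiso's example \cite[Section 5]{KO} is of this type. Write $\gamma=g(t)\,dt$ in a local coordinate. The pull-back of $\cJ_X$ to $Q_p\times C$ contains $g(t)$, because $\psi\wedge\gamma$ descends to $X$. It is stable under $\partial/\partial t$, because $\psi$ descends and $\psi\wedge df=(\partial f/\partial t)\,\psi\wedge dt$. At every point some derivative of $g$ is a unit. Thus $\cJ_X=\cO_X$, and $\D(X)$ has no non-trivial SOD.
\end{example}

\begin{example}
Here the form which does the work has degree $(n-1)/2$. Put $q=p-1$, and let $\mu_p$ act on $\bP^{2q-1}$ with $q$ coordinates of weight $0$ and $q$ of weight $1$. Let $T$ be the intersection of $q-1$ hypersurfaces defined by general invariant forms of degree $p$. It is smooth of dimension $q$, and meets the two fixed linear subspaces in a finite reduced set $F$.

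We have $\omega_T=\cO_T(e)$ with $e=p^2-4p+2$. Its invariant sections are spanned by the monomials of bidegree $\equiv(1,1)$ modulo $p$. These include the bidegrees $(e-1,1)$ and $(1,e-1)$, so they cut out exactly the scheme $F$. Hence the canonical base scheme of $X=(Q_p\times T)/\mu_p$ is a disjoint union of copies of $Q_p/\mu_p$. Corollary \ref{cr:smooth}, applied with $\psi$, shows that $\D(X)$ has no non-trivial SOD. Note that $\Pic^0X=0$, and that $\omega_X$ restricts to a non-trivial torsion line bundle on each of these copies. So neither twisted nor local canonical sections make the base locus smaller.
\end{example}

\subsection{Constraints from the dimension}

\begin{theorem}\label{th:half}
Let $X$ be a smooth projective $n$-fold. An admissible subcategory $\cC\subset\D(X)$ with $\dim\Supp\cC<n/2$ is a universal phantom.
\end{theorem}

\begin{proof}
Let $F_a\subset K_0$ be the subgroup generated by sheaves with support of dimension at most $a$. On a smooth projective variety of dimension $N$ one has $F_a\cdot F_b\subset F_{a+b-N}$. This is a theorem of Grothendieck, which follows from the moving lemma \cite[Example 15.1.5]{Ful}. Applied to $X^3$, it shows that convolution on $K_0(X\times X)$ sends $F_a\times F_b$ to $F_{a+b-n}$.

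By \eqref{eq:supp} we have $[\Pi]\in F_{n-1}$. As $\Pi$ is idempotent, $[\Pi]=[\Pi]^k\in F_{n-k}$ for all $k\ge1$. Hence $[\Pi]=0$.
\end{proof}

Together with Theorem \ref{th:forms} this gives the following.

\begin{corollary}\label{cr:half}
If $\dim V(\cJ_X)<n/2$, then one of the two components of any SOD of $\D(X)$ is a universal phantom.
\end{corollary}

\begin{example}\label{ex:sharp}
Let $n\ge2$, $d=\lceil n/2\rceil$ and $c=n-d$. Apply Lemma \ref{lm:cover} to $Z=\bP^d$, $M=\cO(1)$, $r=2$ and $a=d+2$. We get an $n$-fold $X$ with $\dim\Bs|\omega_X|\le d$. The bundles $\cO(-j)$ are acyclic for $1\le j\le c\le d$, so $i_*\cO_Z$ is exceptional. Its orthogonal contains skyscraper sheaves. Thus neither component of the resulting SOD is a phantom.
\end{example}

\section{Phantoms and free actions}

In this section $S$ is a smooth projective variety and $0\ne\cP\subset\D(S)$ is a universal phantom, with projection kernel $\eta\colon I\to\Pi$. We put $G=\mu_r$ with $r\ge2$, acting trivially on $S$. A \emph{free $G$-variety} is a smooth projective variety with a free action of $G$.

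\begin{theorem}\label{th:free}
There is a constant $d_0$ with the following property. For every $r\ge2$ there exist a free $G$-variety $Z'$ with $\dim Z'\le d_0$ and an equivariant kernel $F\in\D^G(S\times Z')$ whose underlying functor $\D(S)\to\D(Z')$ is fully faithful on $\cP$.
\end{theorem}

For a category generated by an exceptional object, such a conclusion would contradict the holomorphic Lefschetz formula. The hypothesis $[\Pi]=0$ enters only in Lemma \ref{lm:point}.

\subsection{Gluing free $G$-varieties}

The \emph{amplitude} of a complex is the length of the shortest interval containing the degrees of its non-zero cohomology sheaves.

\begin{lemma}\label{lm:image}
Let $T$ be a smooth projective variety and $0\ne K\in\D(T)$. There exist a smooth projective, possibly disconnected, variety $W$, a morphism $q\colon W\to T$ and a line bundle $\xi$ on $W$ such that $q_*\xi$ is a shift of $K$. Moreover $\dim W$ is bounded in terms of $\dim T$ and the amplitude of $K$.
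\end{lemma}

\begin{proof}
After a shift, $K$ is a complex of vector bundles $E^0\to\dots\to E^\ell$, where $\ell$ is at most $\dim T$ plus the amplitude. We first write it as the direct image of a vector bundle (compare \cite{ES}).

Let $L^{-j}=\bigwedge^j\bC^{\ell+1}\otimes\cO(-j)$ be the exact Koszul complex on $\bP^\ell$, and consider the subcomplex
\[
V=\bigoplus_{0\le j\le i\le\ell}E^i\boxtimes L^{-j}\ \subset\ E^\bullet\boxtimes L^\bullet .
\]
Filter it by $i$. The graded pieces are quasi-isomorphic to $E^i\boxtimes\Omega^i_{\bP^\ell}$, placed in degree $0$. So $V$ is quasi-isomorphic to a vector bundle on $T\times\bP^\ell$. Its direct image on $T$ is $E^\bullet$, because $\cO(-j)$ is acyclic for $1\le j\le\ell$.

Next we pass to a spectral cover. Let $\varpi\colon\bP(V)\to T\times\bP^\ell$ be the projection. For $H$ sufficiently ample, $T_\varpi\otimes\varpi^*H$ is globally generated. The zero locus $W$ of a general section is smooth of dimension $\dim T+\ell$. The sheaf $\xi=\cO_W(1)$ has a Koszul resolution with terms $\Omega^j_\varpi(1)\otimes\varpi^*H^{-j}$. Since $\varpi_*\Omega^j_\varpi(1)=0$ for $j\ge1$, we get $\varpi_*\xi\simeq V$.
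\end{proof}

The following is a version of Orlov's gluing theorem \cite{Or2} which keeps the action free and the dimension bounded.

\begin{proposition}\label{pr:glue}
Let $X_1,X_2$ be free $G$-varieties, and let $K\ne0$ be an equivariant kernel from $X_2$ to $X_1$. Then there are a free $G$-variety $Z'$ and equivariant kernels $J_i$ from $X_i$ to $Z'$ such that the functors $J_1,J_2$ are fully faithful and
\[
J_2^RJ_1=0,\qquad J_1^RJ_2\simeq K
\]
as equivariant kernels. The dimension of $Z'$ is bounded in terms of $\dim X_1$, $\dim X_2$ and the amplitude of $K$, independently of $r$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lm:image} on $(X_1\times X_2)/G$ and pull back. We get an equivariant morphism $q=(q_1,q_2)\colon W\to X_1\times X_2$ and a line bundle $\xi$, pulled back from $W/G$, with $q_*\xi\simeq K$. Here we ignore a shift, which can be absorbed in $J_2$.

Write $\xi$ as a quotient of two very ample line bundles on $W/G$. This gives an embedding of $W/G$ into $P_3=\bP^m\times\bP^m$, with $m=2\dim W+1$, such that $\xi$ extends to $P_3$. Choose finite morphisms $X_i/G\to P_i=\bP^{\dim X_i}$, and let $G$ act trivially on $P_1,P_2,P_3$. Then $W$ embeds equivariantly into both
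\[
Z_1=X_1\times P_2\times P_3\quad\text{and}\quad Z_2=P_1\times X_2\times P_3,
\]
compatibly with the finite morphisms to $P=P_1\times P_2\times P_3$.

The push-out $\operatorname{Spec}_P(\cO_{Z_1}\times_{\cO_W}\cO_{Z_2})$ is finite over $P$, hence projective. The action on it is free, and its tangent spaces have dimension at most $\dim Z_1+\dim Z_2$. By Lemma \ref{lm:serre} it lies in a free $G$-variety $Y_0$ of bounded dimension. In $Y_0$ the subvarieties $Z_1,Z_2$ have codimension at least two, and their scheme-theoretic intersection is $W$.

Let $Y_1$ be the blow-up of $Y_0$ along $Z_1$, with exceptional divisor $i\colon D\to Y_1$. The strict transform $j\colon\widetilde Z_2\to Y_1$ is the blow-up of $Z_2$ along $W$. It meets $D$ transversally in a projective bundle over $W$. Let $\pi\colon Z'\to Y_1$ be the blow-up along $\widetilde Z_2$, with exceptional divisor $k\colon D'\to Z'$. Then $Z'$ is a free $G$-variety of dimension $\dim Y_0$. Denote the projections by
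\[
u\colon D\to X_1,\qquad v\colon\widetilde Z_2\to X_2,\qquad w\colon D'\to\widetilde Z_2,
\]
and put
\[
J_1=\pi^*i_*\bigl(u^*(-)\otimes\cO_D(D)\bigr)[-1],\qquad J_2=k_*w^*\bigl(v^*(-)\otimes\xi\bigr).
\]
By the projective bundle and blow-up formulas \cite{Or1}, both functors are fully faithful. Moreover $J_2^R\pi^*=0$, because $w_*\cO_{D'}(D')=0$. Finally $J_1^R=u_*i^*\pi_*$ and $\pi_*k_*w^*=j_*$. Transversal base change therefore gives
\[
J_1^RJ_2=u_*i^*j_*\bigl(v^*(-)\otimes\xi\bigr)\simeq q_{1*}\bigl(q_2^*(-)\otimes\xi\bigr)\simeq K.
\]
These isomorphisms come from duality, base change and the projection formula for equivariant morphisms. So they hold for the equivariant kernels.
\end{proof}

\subsection{A substitute for a fixed point}

From now on \emph{bounded} means bounded independently of $r$. If a $G$-variety $Y$ had a fixed point $y$, then $\cO_y\boxtimes\Pi$ would be an equivariant object with direct image $\Pi$. For a universal phantom an object with this property exists on a free $G$-variety.

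\begin{lemma}\label{lm:point}
There are a free $G$-variety $Y$ of dimension $8$ and an object $\cM\in\D^G(Y\times S\times S)$, with cohomology in a bounded range of degrees, whose direct image on $S\times S$ is $\Pi$ with the trivial action.
\end{lemma}

\begin{proof}
Put $T=S\times S$.

\emph{Step 1.} We unwind the relation $[\Pi]=0$, as in \cite[Section 2]{Tho}. Taking direct sums of the triangles which occur in it with each sign, we find distinguished triangles $A\to B\to C$ and $A'\to B'\to C'$ in $\D(T)$ with
\[
\Pi\oplus U\simeq B\oplus A'\oplus C',\qquad\text{where }U=A\oplus C\oplus B'.
\]
Let $\partial\colon C[-1]\to A$ and $\partial'\colon C'[-1]\to A'$ be the connecting maps. Put $V=(C\oplus C')[-1]$ and $V'=A\oplus A'$. The morphisms $f=\partial\oplus0$ and $g=0\oplus\partial'$ from $V$ to $V'$ have cones $\Pi\oplus U$ and $U$ respectively. None of this depends on $r$.

Define $\kappa\colon V\otimes\bC[G]\to V'\otimes\bC[G]$ to be $f$ on the trivial character and $g$ on all other characters. Then $\Cone(\kappa)\simeq\Pi\oplus(U\otimes\bC[G])$. Thus in $\D^G(T)$
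\begin{equation}\label{eq:twocones}
\Pi\simeq\Cone\bigl(U\otimes\bC[G]\to\Cone(\kappa)\bigr).
\end{equation}

\emph{Step 2.} Let $G$ act on $\bP^1$ by rotations, and let $O$ be a free orbit. For any $N\in\D(T)$, the object $N\otimes\bC[G]$ is the direct image of $\cO_O\boxtimes N$.

Cones can be lifted in the following way. Let $P_1,P_2$ be products of copies of $\bP^1$, let $p_i\colon P_i\times T\to T$ be the projections, and let $\cM_i\in\D^G(P_i\times T)$. Write $\mathrm{pr}_i\colon P_1\times P_2\times T\to P_i\times T$. The objects $\mathrm{pr}_1^*\cM_1$ and $\mathrm{pr}_2^!\cM_2$ have direct images $p_{1*}\cM_1$ and $p_{2*}\cM_2$ on $T$. By adjunction and base change, taking the direct image is a bijection
\[
\Hom(\mathrm{pr}_1^*\cM_1,\mathrm{pr}_2^!\cM_2)\simeq\Hom(p_2^*p_{1*}\cM_1,\cM_2)\simeq\Hom(p_{1*}\cM_1,p_{2*}\cM_2).
\]
Apply this to the two cones in \eqref{eq:twocones}. We obtain an equivariant object on $(\bP^1)^3\times T$ with direct image $\Pi$ and with cohomology in a bounded range. It is supported in $W_0\times T$, where $W_0\subset(\bP^1)^3$ is the set of points having a coordinate in $O$.

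\emph{Step 3.} The action is free near $W_0$. By \cite[Lemma 7.40]{Rou}, applied on the quotient of the free locus, our object is the direct image of an equivariant object on $W_1\times T$ for some invariant thickening $W_1\subset(\bP^1)^3$ of $W_0$. Embed $W_1$ in $Y$ by Lemma \ref{lm:serre} with $e=3$, and push forward.
\end{proof}

The idea of the next proof is as follows. For a fixed point $y$, a cohomology class of the wedge $Y\times\{y\}\cup\{y\}\times Y$ which is pulled back from both factors is a constant. We glue along the analogue of this wedge.

\begin{proof}[Proof of Theorem \ref{th:free}]
Take $Y$ and $\cM$ as in Lemma \ref{lm:point}. Put $\Lambda=H^*(Y,\cO_Y)$ and $\overline\Lambda=\Lambda/\bC$. Let $\iota\colon\D(S)\to\D(Y\times S)$ be the pull-back, so that $\iota^R\iota=\Lambda\otimes I$.

\emph{Step 1: the gluing kernel.} By adjunction $\eta\colon I\to\Pi$ gives an equivariant morphism $\cO_Y\boxtimes I\to\cM$. Complete it to a triangle
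\[
\cI\to\cO_Y\boxtimes I\to\cM .
\]
Its direct image on $S\times S$ is a triangle $C\to\Lambda\otimes I\to\Pi$, whose second map restricts to $\eta$ on $1\otimes I$. Since $\eta_E$ is invertible for $E\in\cP$, so is the composite $C(E)\to\overline\Lambda\otimes E$. Applying this twice, we see that
\begin{equation}\label{eq:CC}
CC(E)\to\Lambda\otimes\Lambda\otimes E\to\overline\Lambda\otimes\overline\Lambda\otimes E
\quad\text{is an isomorphism for }E\in\cP.
\end{equation}

Let $\cI\star\cI\in\D^G(Y\times Y\times S\times S)$ be the convolution over $S$ of two copies of $\cI$, one for each factor $Y$. Define
\[
K=\Cone\bigl(\cI\star\cI\to\cO_{Y\times Y}\boxtimes I\bigr).
\]
We view $K$ as a kernel from $Y\times S$ to itself. It has bounded amplitude. The kernel $\cO_{Y\times Y}\boxtimes I$ is $\iota\iota^R$, so the unit gives an equivariant morphism
\[
\varphi\colon\iota\to\iota\iota^R\iota\to K\iota .
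\]
Also $\iota^RK\iota=\Cone(CC\to\Lambda\otimes\Lambda\otimes I)$. By \eqref{eq:CC}, for $E,E'\in\cP$ the map
\[
\Lambda\otimes\Lambda\otimes\Hom^*(E,E')=\Hom^*(\iota E,\iota\iota^R\iota E')\to\Hom^*(\iota E,K\iota E')
\]
restricts to an isomorphism
\begin{equation}\label{eq:wedge}
(\Lambda\otimes1+1\otimes\Lambda)\otimes\Hom^*(E,E')\xrightarrow{\ \sim\ }\Hom^*(\iota E,K\iota E').
\end{equation}

\emph{Step 2: the embedding.} Apply Proposition \ref{pr:glue} to $X_1=X_2=Y\times S$ and $K$. The resulting $Z'$ has bounded dimension. As $K\simeq J_1^RJ_2$, the morphism $\varphi$ corresponds to an equivariant morphism $J_1\iota\to J_2\iota$. Let $F$ be its cone.

Let $E,E'\in\cP$. Since $J_1,J_2$ are fully faithful and $J_2^RJ_1=0$, there is a long exact sequence
\[
\cdots\to\Hom^k(FE,FE')\to\Hom^k(\iota E,\iota E')^{\oplus2}\xrightarrow{\ \beta\ }\Hom^k(\iota E,K\iota E')\to\cdots
\]
with $\beta(a,b)=\varphi_{E'}\circ a-K(b)\circ\varphi_E$. Because $\varphi$ factors through $\iota\iota^R\iota$, the isomorphism \eqref{eq:wedge} identifies $\beta$ with the tensor product of $\Hom^*(E,E')$ and the map
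\[
\Lambda\oplus\Lambda\to\Lambda\otimes1+1\otimes\Lambda,\qquad(a,b)\mapsto a\otimes1-1\otimes b.
\]
This map is surjective, with kernel $\bC\cdot(1,1)$. For $h\in\Hom^*(E,E')$ the image of $F(h)$ in the middle term is $(\iota h,\iota h)$. Hence $F$ is fully faithful on $\cP$.
\end{proof}

\section{Phantoms in small base loci}

\begin{theorem}\label{th:existence}
Let $\cP$ be a universal phantom. For all sufficiently large $n$ there is a smooth projective $n$-fold $X$ with $\omega_X$ semiample and $\dim\Bs|\omega_X|\le(\log n)^2$, such that $\cP$ is equivalent to an admissible subcategory of $\D(X)$ supported in $\Bs|\omega_X|$.
\end{theorem}

\begin{proof}
We may assume $\cP\ne0$. Let $r=p_1\cdots p_s$ be a product of distinct primes $p_i\ge5$, and let $G=\mu_r$. Take $Z'$ and $F$ from Theorem \ref{th:free}, and put $Z_0=Z'/G$.

\emph{Step 1: descent.} The kernel $F$ descends to a kernel $F_0$ from $S$ to $Z_0$. For a character $\theta$ of $G$, let $L_\theta$ be the associated line bundle on $Z_0$. For $E,E'\in\cP$ the bijection
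\[
\Hom^*(E,E')\to\Hom^*(FE,FE')=\bigoplus_\theta\Hom^*(F_0E,F_0E'\otimes L_\theta)
\]
factors through the summand $\theta=1$. So $F_0$ is fully faithful on $\cP$, and
\begin{equation}\label{eq:orth}
\Hom^*(F_0E,F_0E'\otimes L_\theta)=0\qquad(\theta\ne1).
\end{equation}

\emph{Step 2: a fibration with $K$-trivial fibers.} Let $Q=\prod_iQ_{p_i}$. Let a second copy $G_1=\prod_i\mu_{p_i}$ of $\mu_r$ act on $Q$ by the standard actions, and trivially on $Z'$. Let $G=\prod_i\mu_{p_i}$ act on $Q$ by scaling the coordinate $x_0$ of each factor. The two actions commute. Since $G$ acts freely on $Z'$ and $G_1$ acts freely on $Q$, the group $G\times G_1$ acts freely on $Z'\times Q$. Consider
\[
f\colon Z=(Z'\times Q)/(G\times G_1)\to Z_0,
\]
and let $\lambda$ be the line bundle on $Z$ given by a faithful character of $G_1$.

The algebra $H^*(Q,\cO_Q)$ is an exterior algebra with one generator for each factor. The group $G_1$ acts trivially on it, and $G$ acts on the $i$-th generator by a character of order $p_i$. We draw three conclusions.
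\begin{enumerate}
\item $f_*\lambda^j=0$ unless $r$ divides $j$.
\item $\mathcal H^0(f_*\cO_Z)=\cO_{Z_0}$, and the other cohomology sheaves of $f_*\cO_Z$ are direct sums of bundles $L_\theta$ with $\theta\ne1$.
\item $\omega_Z=f^*\omega'$ for a line bundle $\omega'$ on $Z_0$, since $\omega_Q$ has a $G_1$-invariant trivialization.
\end{enumerate}
By (2) and \eqref{eq:orth}, the functor $f^*F_0$ is fully faithful on $\cP$.

\emph{Step 3: the ambient variety.} Choose a line bundle $H$ on $Z_0$ such that $H$ and $H\otimes\omega'$ are globally generated, and put $M=f^*H\otimes\lambda$. Let $1\le c<r$ be arbitrary. Take $a=r-1$ in Lemma \ref{lm:cover}, so that $b=r(r-2)\ge c$. Then $M^r=f^*H^r$ and $\omega_Z\otimes M^b=f^*(\omega'\otimes H^b)$ are globally generated, and $\omega_Z\otimes M^c$ is semiample. By (1) and the projection formula,
\[
\Hom^*(f^*N\otimes M^j,f^*N')=0\qquad(N,N'\in\D(Z_0),\ 1\le j\le c).
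\]
The lemma now gives $i\colon Z\to X$ of codimension $c$, with $\omega_X$ semiample and
\[
\dim\Bs|\omega_X|\le\dim Z\le d_0+\sum_i(p_i-2),
\]
such that $i_*f^*F_0$ is fully faithful on $\cP$. The restriction of this functor to $\cP$ has both adjoints, so its image is admissible. The image is supported in $Z\ne X$, hence in $\Bs|\omega_X|$ by Theorem \ref{th:forms}(1).

\emph{Step 4: the choice of $r$.} Given $n$, let the $p_i$ be the primes between $5$ and $2\log n$. By the prime number theorem, $r=n^{2+o(1)}$ and $\sum_ip_i=o((\log n)^2)$. Recall that $d_0$ does not depend on $r$. So for large $n$ we have $\dim Z\le(\log n)^2$, and $c=n-\dim Z$ satisfies $1\le c<r$.
\end{proof}

\end{document}
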